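\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}\newtheorem{remark}{Remark}

\title{A quantum uniquely ergodic Euclidean domain,\\ and observability of the Schr\"odinger equation}
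\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $n\geq4$ we construct a bounded connected open subset of $\R^n$ whose Dirichlet Laplacian is quantum uniquely ergodic: every sequence of eigenfunctions equidistributes in phase space. The domain is a ball from which thin radial needles, accumulating at the sphere, have been removed. This answers a question raised by Privat, Tr\'elat and Zuazua in their study of optimal observation sets. In this domain the Schr\"odinger observability Gramian of a Jordan measurable set is, modulo a compact operator, the observation time multiplied by the volume fraction of the set. In particular, the equation is observable from every nonempty open set in every time. The construction is probabilistic, and uses neither arithmetic structure nor hyperbolic dynamics.
\end{abstract}

\noindent\textbf{Keywords:} quantum unique ergodicity, Dirichlet Laplacian, Schr\"odinger equation, observability, perforated domain, random potential.

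\medskip
\noindent\textbf{AMS classification:} 58J51, 35P20, 93B07, 35B27, 60B20.

\section{Introduction}
\subsection{Presentation of the problem}
Let $\Omega\subset\R^n$ be bounded, open and connected. Let $(\phi_j)$ be an orthonormal basis of eigenfunctions of the Dirichlet Laplacian, with eigenvalues $\lambda_j^2$. Privat, Tr\'elat and Zuazua \cite{PTZ} showed that placing sensors for the wave and Schr\"odinger equations leads to maximizing $\inf_j\int_\omega|\phi_j|^2$ among sets $\omega$ of given volume. Several of their results assume that the whole sequence $|\phi_j|^2dx$ converges to the uniform measure. This is quantum unique ergodicity (QUE) on the base. They stress that no domain of dimension larger than one is known to have this property.

The full QUE property is a statement in phase space. Extend functions by zero, and let $\Op_h$ be the semiclassical Weyl quantization on $\R^n$. Let $\mu_\Omega$ be the uniform probability measure on $\Omega\times S^{n-1}$. We say that $\Omega$ is QUE if, for every orthonormal eigenbasis and every $a\in C_c^\infty(\R^{2n})$,
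$$\langle\Op_{1/\lambda_j}(a)\phi_j,\phi_j\rangle\longrightarrow\int a\,d\mu_\Omega .$$

\begin{quote}
\textbf{Problem.} \textit{Is there a bounded Euclidean domain of dimension at least two that is QUE?}
\end{quote}

\subsection{Brief state of the art}
When the billiard flow is ergodic, equidistribution holds along a subsequence of density one \cite{GL,ZZ}. In rational polygons the same is true on the base \cite{MR}. Exceptional subsequences do occur in almost every stadium \cite{Hassell}. For dispersing billiards, QUE is supported by numerical evidence \cite{Barnett}. On closed negatively curved manifolds it is the conjecture of Rudnick and Sarnak \cite{RS}. Lindenstrauss proved it for Hecke eigenfunctions of compact arithmetic surfaces \cite{Lin}, and \cite{An,DJN} restrict the possible limits in other cases. See \cite{No} for a recent survey.

Randomness has been used in several ways. Random eigenbases of the sphere equidistribute \cite{VdK}, and so do eigenvectors of Wigner matrices \cite{BY}. Ingremeau and Vogel \cite{IV} obtain improved sup-norm bounds under random pseudodifferential perturbations in negative curvature. The closest result to ours is that of Chatterjee and Galkowski \cite{CG}, who make a Dirichlet Laplacian QUE by adding a small random operator. Their perturbation is nonlocal, so the resulting operator is no longer the Laplacian of a domain. To our knowledge, the problem above has remained open in every dimension.

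\subsection{Short description of the main results}
Let $\B$ be the open unit ball of $\R^n$.

\begin{theorem}\label{main}
Let $n\geq4$ and $0<\varepsilon_0<1$. There is a connected open set $\Omega$ with
$$\{|x|\leq1-\varepsilon_0\}\subset\Omega\subset\B,\qquad|\B\setminus\Omega|<\varepsilon_0,\qquad|\partial\Omega|=0,$$
that is QUE. More precisely, for all $\varepsilon>0$ and $a\in C_c^\infty(\R^{2n})$,
$$\langle\Op_{1/\lambda}(a)\psi,\psi\rangle\longrightarrow\int a\,d\mu_\Omega\qquad(\lambda\to\infty),$$
uniformly over unit vectors $\psi\in\operatorname{span}\{\phi_j:|\lambda_j-\lambda|\leq\lambda^{-\varepsilon}\}$.
\end{theorem}

In this domain, only the volume of a sensor matters at high frequency.

\begin{corollary}\label{cor}
Let $\omega\subset\Omega$ satisfy $|\omega|>0$ and $|\partial\omega|=0$, and let $T>0$. Then $\int_\omega|\phi_j|^2\to|\omega|/|\Omega|$, and
$$\int_0^Te^{it\Delta}\one_\omega e^{-it\Delta}\,dt-T\frac{|\omega|}{|\Omega|}\,\mathrm{Id}$$
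is compact on $L^2(\Omega)$. The Schr\"odinger equation is observable from $\omega$ in time $T$.
\end{corollary}

The proof has three ingredients.

\smallskip\noindent\emph{Needles.} Up to any given frequency, a fine family of holes acts as a nonnegative potential \cite{CM}. If the holes are thin radial needles, then at all higher frequencies they exert almost no radial force, so they trap nothing. At frequency $\lambda$ our domain therefore looks like a nontrapping obstacle, about which little else is known, surrounded by a potential of our choice. We take a steep wall plus two random fields.

\smallskip\noindent\emph{A slow field.} It randomizes phases, and prevents the obstacle from sending a wave back to its source.

\smallskip\noindent\emph{A fast field.} It is Gaussian and oscillates at the wavelength. To control all quasimodes at once, it is enough to control those that are polynomials of moderate degree in this field. Each of these splits into an outgoing and an incoming part. The densities of both parts are stationary for a Markov chain with a spectral gap.

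\smallskip
Several ideas come from elsewhere. Lemma \ref{free} is an instance of the intrinsic freeness of \cite{BBvH}, and our resolvent $M$ approximately solves a matrix Dyson equation \cite{AEK}. Treating the randomness as a quantum register with few excitations is inspired by \cite{Zh}. Matrix concentration was applied to weak random potentials in \cite{BDH}. Lemma \ref{stein} is a variant of Stein's method for concentration \cite{Ch}. Section \ref{secweyl} adapts the classical argument that Weyl asymptotics improve when periodic rays are rare \cite{Ivrii}.

Section \ref{secconstr} constructs $\Omega$. Section \ref{secmodel} reduces Theorem \ref{main} to three propositions, which are proved in Sections \ref{secslow} and \ref{secfast}. Section \ref{seccomments} contains the proof of Corollary \ref{cor} and some open problems. We use semiclassical calculus and WKB constructions as in \cite{Zw}.

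\section{Preliminaries: construction of the domain}\label{secconstr}
We write $r=|x|$, and $\|\cdot\|_E$ for the norm of $L^2(E)$. Constants $c,C>0$ may change from line to line.

We shall use the Rellich--Morawetz identity. Let $O$ be a bounded Lipschitz domain with outer normal $\nu$. Let $U$ and $m$ be real and smooth, and let $u\in H_0^1(O)$ satisfy $(-\Delta+U-\lambda^2)u=g\in L^2$. Then
\begin{multline}\label{rellich}
\int_O\Big(\nabla^2m(\nabla u,\nabla\bar u)-\big(\tfrac14\Delta^2m+\tfrac12\nabla m\cdot\nabla U\big)|u|^2\Big)-\frac12\int_{\partial O}\partial_\nu m\,|\partial_\nu u|^2\\
=\Re\int_Og\,\big(\nabla m\cdot\nabla\bar u+\tfrac12\bar u\,\Delta m\big).
\end{multline}
The boundary regularity needed for this integration by parts is in \cite{JK}.

\subsection{Thin radial holes}
Let $I\subset(1/2,1)$ be a compact interval and let $q\geq0$ be a function on the shell $\{r\in I\}$. Assume that $q^{1/(n-3)}$ is Lipschitz, piecewise smooth, positive inside the shell, and vanishes exactly to first order on its boundary. Let $Z\subset S^{n-1}$ be a finite union of closed caps.

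For small $d$, partition $S^{n-1}$ into cells $S_l$ of diameter at most $Cd$, each containing a cap of radius $d$ with center $e_l$. To each cell disjoint from $Z$, attach the \emph{needle}
$$\{re:\ r\in I,\ \dist(e,e_l)\leq R_l(r)\},\qquad (n-3)|S^{n-2}|\,R_l(r)^{n-3}=|S_l|\,r^2q(re_l).$$
Let $F^d$ be the union of the needles, and put $\rho=d^{(n-1)/(n-3)}\ll d$. Then $|R_l|+|R_l'|\leq C\rho$. Writing $|\partial F^d|$ for the area, we obtain
$$\sup_{\partial F^d}|x\cdot\nu|+|\partial F^d|+|F^d|\leq C\rho .$$
Given a large number $\Theta$, the \emph{tube} of a needle is the $\Theta\rho$-neighborhood of its axis $Ie_l$.

\begin{lemma}\label{needles}
(i) For every $\epsilon>0$ there are $\Theta$ and $\Lambda$ with the following property, for all small $d$ and all $\lambda=1/h\geq\Lambda$. If $u$ is $H^1$ near the shell and vanishes on $F^d$, then
\begin{equation}\label{force}
\Big(\sup_{\partial F^d}|x\cdot\nu|+|\partial F^d|\Big)\int_{\partial F^d}|h\partial_\nu u|^2\leq\epsilon\big(\|u\|^2+\|h\nabla u\|^2+\|(h\Delta+\lambda)u\|^2\big).
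\end{equation}
The first two norms are taken on the $d$-neighborhood of the shell, and the last on the tubes minus $F^d$.

(ii) Let $d\to0$. If $u_d\rightharpoonup u$ in $H_0^1(\B)$ and $u_d=0$ on $F^d$, then
$$\liminf\int|\nabla u_d|^2\geq\int|\nabla u|^2+\int q\,\one_{x/r\notin Z}\,|u|^2 .$$
There are functions $0\leq w^d\leq1$, vanishing on $F^d$, such that for smooth $u$ the sequence $u_d=w^du$ converges weakly to $u$ and attains this bound as a limit.
\end{lemma}

The point is that $\Lambda$ does not depend on $d$.

\begin{proof}
(i) Multiply $u$ by a cutoff at scale $\Theta\rho$ that is supported in one tube and equals $1$ near its needle. Apply \eqref{rellich} with $U=0$ and with $m$ the distance to the line $\R e_l$, regularized as $(m^2+t^2)^{1/2}$ with $t\to0$. This line has codimension at least $3$, so $m$ is convex and $\Delta^2m\leq0$. On the needle, $\partial_\nu m\leq-1/2$. Hardy's inequality then gives
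$$\int_{\partial(\text{needle})}|\partial_\nu u|^2\leq C\big(\|(\Delta+\lambda^2)u\|+(\Theta\rho)^{-1}N_l\big)N_l,\qquad N_l=\|\nabla u\|+(\Theta\rho)^{-1}\|u\|,$$
with all norms on the tube. The cylinders of radius $d/4$ around the axes are disjoint. The Sobolev--Poincar\'e inequality in their cross sections gives
$$\sum_lN_l^2\leq C\|\nabla u\|^2+C(\Theta\rho)^{n-3}d^{1-n}\|u\|^2=C\|\nabla u\|^2+C\Theta^{n-3}\|u\|^2 .$$
Hence \eqref{force} holds with constant $C(\Theta^{-1}+\rho)$ as soon as $\lambda^2\geq\Theta^{n-3}$.

(ii) For fixed $r$, the holes in $S^{n-1}$ have the critical size of \cite{CM}, with capacity density $r^2q\one_{Z^c}$. Apply the lower bound of \cite{CM} to the tangential gradient on each sphere, and use Fatou's lemma. The radial derivative is handled by weak lower semicontinuity. For $w^d$ take, on each sphere, the usual corrector. It is an affine function of $\dist(e,e_l)^{3-n}$, going from $0$ at distance $R_l(r)$ to $1$ at distance $d$. Its tangential energy converges to the capacity density. In the same region $|\partial_rw^d|\leq C\rho R_l^{n-4}\dist(e,e_l)^{3-n}$, whence $\|\partial_rw^d\|\to0$.
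\end{proof}

\subsection{The random potential}
Let $V>0$ be smooth, radial and nondecreasing on $\B$, with $V=e^{1/(1-r)}$ for $r\geq1/2$. Put $W=V+\frac12rV'$. Fix $r_*>1-\varepsilon_0$ close to $1$.

\emph{The slow field.} Choose points $x_k$, with radii $\ell_k=\exp(-(1-|x_k|)^{-1/2})$, such that the balls $B(x_k,\ell_k)$ cover $\{r_*\leq r<1\}$ and the balls $B(x_k,4\ell_k)$ have bounded overlap. Let $0\leq\varphi_k\leq1$ be a fixed smooth bump, rescaled to equal $1$ on $B(x_k,2\ell_k)$ and to vanish outside $B(x_k,3\ell_k)$. Set
$$Y=\sum_k\varpi_k\,V(x_k)^{0.9}\varphi_k,\qquad U=V+Y.$$
The $\varpi_k$ are independent, with density proportional to $e^{-1/(1-t^2)}$ on $(-1,1)$.

\emph{The fast field.} Let $\widehat K$ be smooth and radial, with values in $[0,1]$, equal to $1$ on $B(0,4)$ and supported in $B(0,5)$. Let $G_i$ be the convolution of $K_i=2^{in}K(2^i\cdot)$ with a real white noise on $\R^n$. All these noises are independent of each other and of $Y$. Let $\chi_0$ be smooth, with values in $[0,1]$, equal to $1$ on $[10^{-2},10^2]$ and supported in $[10^{-3},10^3]$. Set
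$$X_i=e^{-i^{1/4}}\,2^{i(3-n)/2}\,\chi_0(4^{-i}W)\,G_i\qquad(i\geq1).$$
Outside an event of probability $Ce^{-ci^4}$,
\begin{equation}\label{sup}
\|X_i\|_\infty\leq i^2e^{-i^{1/4}}2^{3i/2}.
\end{equation}
Let $\mathcal V=U+\sum X_i$, where we omit the terms violating \eqref{sup}. Almost surely only finitely many are omitted. We have $\mathcal V/V\to1$ as $r\to1$, and we choose $r_*$ so that $V/2\leq\mathcal V\leq2V$ for $r\geq r_*$.

\subsection{Replacing the potential by needles}
Take compact intervals $I_j\subset(r_*,1)$ moving towards $1$, each meeting only its neighbors. Take radial functions $w_j\geq0$ supported in $I_j$ that satisfy the assumptions made on $q$, with $\sum w_j\leq1$ and equality near $r=1$.

We define unions of needles $F_j$ and unions of caps $Z_j$ by induction, starting from $Z_0=\emptyset$. Write $F_{\leq j}=F_1\cup\dots\cup F_j$, and let $H_j$ be the Dirichlet realization on $\B\setminus F_{\leq j}$ of
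$$-\Delta+\mathcal V\Big(w_{j+1}\one_{x/r\notin Z_j}+\sum_{i\geq j+2}w_i\Big).$$
Inverses are extended by zero to $L^2(\B)$.

At step $j$, let $\delta_j\in(0,1]$ be a lower bound for the distance between $F_{\leq j-1}$ and $\{r\in I_j,\ x/r\notin Z_{j-1}\}$. Apply Lemma \ref{needles} with
$$q=w_j\mathcal V,\qquad Z=Z_{j-1},\qquad\epsilon=\epsilon_j:=10^{-j}\varepsilon_0\delta_j .$$
This gives $\Theta_j$ and $\Lambda_j$. Enlarge $\Lambda_j$ so that it exceeds $2\Lambda_{j-1}$, $1/\delta_j$ and $\sup_{I_{j+1}}V^2$. Let $F_j=F^d$, and let $Z_j$ be the union of the caps of radius $4\Theta_j\rho$ around the directions of these needles.

As $d\to0$ we have $|Z_j|\to0$. Lemma \ref{needles}(ii) and the compactness of $H^1_0(\B)\subset L^2(\B)$ then give $\|H_j^{-1}-H_{j-1}^{-1}\|\to0$. This is uniform in the values of $\mathcal V\in[V/2,2V]$ beyond the $j$th shell. Indeed, along a sequence of such potentials converging locally in the weak star sense, both quadratic forms have the same $\Gamma$-limit. We take the first $d$ in a fixed null sequence for which:
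\begin{itemize}
\item \eqref{force} holds, and $|F_j|\leq\epsilon_j$;
\item the tubes lie in the cones over their cells and avoid the shells $I_{j\pm2}$;
\item $\|H_j^{-1}-H_{j-1}^{-1}\|\leq\Lambda_j^{-10}$, uniformly as above.
\end{itemize}
Thus $\Lambda_j$ and $F_j$ depend only on the values of $\mathcal V$ in the first $j$ shells, and no tube meets another needle. Define
$$\Omega=\B\setminus\bigcup_jF_j .$$
The needles are disjoint and locally finite in $\B$. So $\Omega$ is open and connected, and it has the geometric properties stated in Theorem \ref{main}. The forms of the $H_j$ $\Gamma$-converge to the Dirichlet form of $\Omega$, since their potentials are nonnegative and leave every compact subset of $\B$. Therefore
\begin{equation}\label{hybrid}
\|(-\Delta_\Omega)^{-1}-H_j^{-1}\|\leq2\Lambda_{j+1}^{-10}.
\end{equation}
We shall prove that $\Omega$ satisfies Theorem \ref{main} almost surely.

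\section{The model operator at a given frequency}\label{secmodel}
\subsection{Preliminary remarks}
After decreasing $\varepsilon$, we may assume that $\lambda^2$ is a large integer. Put $h=1/\lambda$ and $L=\log\lambda$. Define $J$ by $\Lambda_J\leq\lambda<\Lambda_{J+1}$. The set $F=F_{\leq J}$ lies in $\{V\leq\lambda^{1/2}\}$, and it is determined by the random terms whose supports meet that region. We condition on those terms. An event holds \emph{with overwhelming probability} if its complement has probability $O(\lambda^{-C})$ for every $C$, uniformly in this conditioning.

Choose $i_0$ with $\lambda\leq2^{i_0}<2\lambda$, and write
$$hX_{i_0}=\sigma\chi G,\qquad\chi=\chi_0(4^{-i_0}W),\qquad G=G_{i_0},\qquad\sigma^2=\Gamma h^{n-1},\qquad\eta=e^{-L^{1/3}} .$$
Here $\Gamma\asymp e^{-2i_0^{1/4}}$. A quantity is \emph{tempered} if it is $O(\Gamma^{-C})$ for some $C$. It is \emph{negligible} if it is $O(\Gamma^C)$ for all $C$. The sign $\approx$ denotes a negligible difference. Thus $L^C\ll\Gamma^{-c}$, while $\eta$, $\eta^{-C}e^{-c\sqrt L}$ and $\lambda^{-c}$ are negligible.

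On $\cO=\{V<4\lambda^2\}\setminus F$, with Dirichlet conditions, define
$$P_0=-h\Delta-\lambda+hU,\qquad P_1=P_0+hX',\qquad\mathcal P=P_1+\sigma\chi G .$$
Here $X'$ is the sum of the $X_i$ with $i\neq i_0$ and $4^i\geq\lambda^{1.3}$, restricted to $\{V\leq3\lambda^2\}$. It vanishes on $\{V\leq\lambda^{1.29}\}$. Functions and bounded operators on $\cO$ are extended by zero to $\R^n$.

\begin{lemma}\label{reduction}
Almost surely, every $\psi$ as in Theorem \ref{main} is within $o(1)$ of a unit vector $\tilde\psi$ with $\|\mathcal P\tilde\psi\|\leq\lambda^{-c}$, where $c=c(\varepsilon)>0$.
\end{lemma}
\begin{proof}
By \eqref{hybrid}, $\psi$ is within $o(1)$ of its spectral projection $\psi'$ on $\{|H_J-\lambda^2|\leq\lambda^{1-\varepsilon/2}\}$. Pair $(H_J-\lambda^2)\psi'$ with $\psi'$ times the square of a cutoff supported in $\{V\geq\frac32\lambda^2\}$. This shows that $\psi'$ and $h\nabla\psi'$ have norm at most $hL^C$ on $\{V\geq2\lambda^2\}$. Cut $\psi'$ off between $V=2\lambda^2$ and $V=3\lambda^2$. On the remaining region, the potentials of $h(H_J-\lambda^2)$ and $\mathcal P$ differ by $O(\lambda^{-0.02})$, by \eqref{sup}.
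\end{proof}

We use the regions
$$\cI=\{V\leq\lambda^{1.2}\},\quad\cZ=\{\lambda^{1.2}<V\leq\lambda^2/2\},\quad\cC=\{\chi=1\},\quad\cC'=\{\lambda^2/10\leq W\leq10\lambda^2\}.$$
Then $\cC'\subset\cC\subset\supp\chi\subset\cZ$, and $|\cZ|\to0$. The thickness of $\cC'$ and its distance to the complement of $\cC$ are of order $L^{-2}$. On $\cO$, the derivatives of order $j$ of $h^2U$ are $O(L^{2j})$, and $|h^2Y|\leq Ch^{0.2}$. Finally, set
$$N=(1+P_0^2)^{1/4},\qquad\|u\|_\pm=\|N^{\pm1}u\|,$$
so that $\|u\|_+\leq\|P_0u\|_-+\|u\|$.

\subsection{A priori estimates}
An \emph{absorber} is a smooth function $\alpha\geq0$, supported in $\{V\geq\lambda\}$, which is bounded by $\lambda^{o(1)}$ together with each of its derivatives.

\begin{lemma}\label{virial}
Let $u$ belong to the domain of $P_0$.

(a) Suppose that $\supp u\subset\{W\leq\lambda^2/4\}$ and $P_0u=f+\sqrt\alpha\,g$, where $\alpha$ is an absorber. Then
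$$\|u\|^2+\int|P_0u|\,(|u|+|h\nabla u|)\leq C\big(\|f\|+\|g\|+\|\sqrt\alpha\,u\|\big)^2 .$$

(b) If $\supp u\subset\{W\geq R\lambda^2\}$ with $R\geq4$, then $\|u\|\leq CR^{-1}\|P_0u\|$.

(c) In general, $\|u\|_+\leq L^C(\|P_0u\|_-+\|u\|_{\cC'})$.
\end{lemma}
\begin{proof}
For real smooth $\vartheta$,
\begin{equation}\label{energy}
\int\vartheta|h\nabla u|^2=\int\Big(\vartheta(1-h^2U)+\frac{h^2}2\Delta\vartheta\Big)|u|^2+h\Re\int\vartheta\,\bar u\,P_0u .
\end{equation}
Together with \eqref{rellich} for $m=r^2/2$, this gives
$$\int\big(1-h^2(U+\tfrac12x\cdot\nabla U)\big)|u|^2=\frac12\int_{\partial\cO}x\cdot\nu\,|h\partial_\nu u|^2+O\Big(\int|P_0u|(|u|+|h\nabla u|)\Big).$$
Moreover $h^2(U+\frac12x\cdot\nabla U)=(1+o(1))h^2W+o(1)$.

In case (a), the left side is at least $\frac12\|u\|^2$. The boundary term is absorbed by \eqref{force}, because $\sum\epsilon_j\leq1/9$. The last term is estimated by Cauchy--Schwarz and by \eqref{energy} with $\vartheta=1$ and $\vartheta=\alpha$. In case (b), the left side is at most $-\frac R2\|u\|^2$, and the boundary term is nonnegative.

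Applying (a) and (b) to cutoffs of $u$ whose gradients are supported inside $\cC'$, we get $\|u\|\leq L^C(\|P_0u\|+\|u\|_{\cC'})$. Use this for $\one_{|P_0|\leq1}u$. The rest of $u$ has $\|\cdot\|_+$ norm at most $2\|P_0u\|_-$. This proves (c).
\end{proof}

Next take $m=(\varrho^2+|x-y|^2)^{1/2}$ in \eqref{rellich}, with $\varrho\geq h$. For $u$ compactly supported in $\cO$ we obtain the Morrey--Campanato estimate of \cite{PV}:
\begin{equation}\label{morawetz}
\int_{B(y,2\varrho)}\Big(\frac{|h\nabla u|^2}\varrho+\frac{h^2|u|^2}{\varrho^3}\Big)\leq C\int|h^2\nabla U|\,|u|^2+C\int|P_0u|\,(|u|+|h\nabla u|).
\end{equation}

\begin{lemma}\label{smoothing}
Suppose that $\lambda\leq V(y)\leq\frac23\lambda^2$ and $\varrho\geq h$, or that $\lambda\leq V(y)\leq3\lambda^2$ and $\varrho=h$. Then $\|u\|^2_{B(y,\varrho)}\leq L^C\varrho\|u\|_+^2$. By duality, $\|f\|_-^2\leq L^C\varrho\|f\|^2$ when $f$ is supported in this ball.
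\end{lemma}
\begin{proof}
We may assume $\varrho\leq L^{-3}$. The part of $u$ where $|P_0|\geq\lambda$ satisfies the bound trivially. Split the rest into $O(L)$ dyadic spectral pieces. Cut each piece off away from $\partial\cO$ and apply \eqref{morawetz}, whose right side is then at most $L^C\|u\|_+^2$. This settles the case $\varrho=h$. In the other case, also use \eqref{energy} with a cutoff $\vartheta$ at scale $\varrho$, noting that $1-h^2U\geq1/4$ on its support.
\end{proof}

\begin{lemma}\label{kato}
Fix $Y$ and a set $E$. Outside an event of probability $e^{-L^3}$, both $X=X'$ and $X=X_{i_0}$ satisfy
$$\|N^{-1}\one_E\,hXN^{-1}\|\leq\Gamma^{1/3}\,\|\one_EN^{-1}\| .$$
\end{lemma}
\begin{proof}
There are $O(L)$ relevant indices $i$. For each of them $2^i\leq L^C\lambda$ and $e^{-i^{1/4}}\leq\Gamma^{0.4}$. The terms containing a factor $\one_{|P_0|>\lambda}$ are bounded using \eqref{sup}. What remains of each $X_i$ is a centered selfadjoint Gaussian matrix $\mathsf X$ of size at most $\lambda^C$. We use the bound $\mathbb P(\|\mathsf X\|\geq t)\leq2\lambda^C\exp(-t^2/(2\|\E\mathsf X^2\|))$ from \cite{Tropp}.

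Let $\mathsf B$ be the compression of $N^{-2}$ to $\supp X_i\cap\{V\leq3\lambda^2\}$, and let $K_{i,z}$ be multiplication by $K_i(\cdot-z)$. By Lemma \ref{smoothing},
$$\|\E\,G_i\mathsf BG_i\|=\Big\|\int K_{i,z}\mathsf BK_{i,z}\,dz\Big\|\leq\|K_i\|_{L^1}\sup_z\big\||K_{i,z}|^{1/2}\mathsf B^{1/2}\big\|^2\leq L^C2^{in}\max(2^{-i},h).$$
Hence $\|\E\mathsf X^2\|\leq L^C\Gamma^{0.8}\|\one_EN^{-1}\|^2$, and the claim follows.
\end{proof}

\subsection{The averaged resolvent}
Let $\beta=\beta(hD)$ be a smooth radial Fourier cutoff, equal to $1$ for $|\xi|\leq12$. Ellipticity and interpolation give
\begin{equation}\label{elliptic}
\|(1-\beta)u\|_{\cZ}\leq L^Ch^{1/2}\|u\|_+ .
\end{equation}
Our point sources are $v_y=h^{(n-1)/2}\beta\delta_y$. By Lemma \ref{smoothing}, $\|v_y\|_-\leq L^C$ for $y$ near $\cZ$. For $y\in\cZ$, put $\kappa(y)=(1-h^2V(y))^{1/2}$ and
$$g_y(z)=\int\frac{e^{iz\cdot\xi/h}\beta(\xi)^2}{|\xi|^2-\kappa(y)^2-i0}\frac{d\xi}{(2\pi)^n},\qquad s(y)=\Gamma\int\frac{\widehat K\big(2^{-i_0}\lambda(\xi-\kappa(y)e)\big)^2}{|\xi|^2-\kappa(y)^2-i0}\frac{d\xi}{(2\pi)^n},$$
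where $e$ is any unit vector. Then $|s|\leq C\Gamma$, and
$$\gamma:=\Im s=\Gamma\,\Im g_y(0)\asymp\Gamma.$$
We extend $s$ and $\gamma$ smoothly to $\R^n$ with the same bounds. Let $\theta$ be a smooth radial cutoff that vanishes for $V\leq\lambda^{1.22}$ and equals $1$ for $V\geq\lambda^{1.23}$. Define
$$P=P_1-s\chi^2-i\eta\theta,\qquad M=P^{-1},\qquad k(x,y)=(\beta Mv_y)(x)=k(y,x).$$
The operator $M$ does not depend on $G$, and
\begin{equation}\label{ward}
\Im M=M^*(\gamma\chi^2+\eta\theta)M=M(\gamma\chi^2+\eta\theta)M^* .
\end{equation}

For every absorber $\alpha$ and every realization of the fields,
\begin{equation}\label{crude}
\|(P-i\alpha)^{-1}\|\leq L^C/\eta .
\end{equation}
Indeed, if $(P-i\alpha)u=f$, then $\|\sqrt{\alpha+\eta\theta}\,u\|^2\leq\|f\|\|u\|$. One then cuts $u$ off in $\{\lambda^{1.25}\leq V\leq\lambda^{1.27}\}$ and applies Lemma \ref{virial}(a).

On the event of Lemma \ref{kato} for $X'$ and $E=\R^n$, Lemma \ref{virial}(c) also holds with $P$ in place of $P_0$. Since $c\Gamma\|u\|_{\cC}^2\leq\|Pu\|_-\|u\|_+$, on this event we have
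\begin{equation}\label{Mbound}
\|u\|_+\leq L^C(\|Pu\|_-+\|u\|_{\cC'}),\qquad\|NMN\|\leq L^C/\Gamma .
\end{equation}

Finally, introduce the positive trace class operators
$$\rho_+=\int\gamma\chi^2(y)\,\langle\cdot,Mv_y\rangle Mv_y\,dy=h^{n-1}M\beta\gamma\chi^2\beta M^*,\qquad\rho_-=h^{n-1}M^*\beta\gamma\chi^2\beta M .$$
Their kernels are complex conjugates of each other.

\subsection{Three propositions, and proof of Theorem \ref{main}}
Below, $A$ is a deterministic selfadjoint operator on $L^2(\R^n)$. It may depend on $\lambda$, but its norm is bounded.

\begin{proposition}[No return to the source]\label{noreturn}
With overwhelming probability, uniformly for $y\in\cZ$ and $|x-y|\leq h^{0.95}$,
$$\langle Mv_y,v_x\rangle\approx g_y(x-y),\qquad\langle MAMv_y,v_y\rangle\approx0 .$$
\end{proposition}

\begin{proposition}[Local Weyl law]\label{weyl}
Let $A=\one_\cI\Op_h(a)\one_\cI$, where $a\in C_c^\infty(\R^{2n})$ is real or $a=1$. When \eqref{Mbound} holds, $\Tr(A\rho_+)\approx\Tr(A\rho_-)$. Almost surely, $\Tr(A\rho_+)\to c_n|\Omega|\int a\,d\mu_\Omega$, where $c_n>0$ depends only on $n$.
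\end{proposition}

\begin{proposition}[All quasimodes are alike]\label{alike}
Suppose that $\Tr(A\rho_+)\approx\Tr(A\rho_-)$ whenever \eqref{Mbound} holds, and let $c>0$. With overwhelming probability, all unit vectors $\psi$ with $\|\mathcal P\psi\|\leq\lambda^{-c}$ satisfy
$$\langle A\psi,\psi\rangle\approx\Tr(A\rho_+)/\Tr\rho_+ .$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
By the Borel--Cantelli lemma, we may assume that all the conclusions above hold for large $\lambda$, for rational $c$ and for a countable dense family of symbols. By Lemma \ref{reduction}, we may assume that $\|\mathcal P\psi\|\leq\lambda^{-c}$.

Using \eqref{elliptic}, the symmetry of $k$, \eqref{ward} and Proposition \ref{noreturn}, we find
$$\Tr(\one_\cZ\rho_\pm)\approx\int_\cZ\int\gamma\chi^2(y)|k(x,y)|^2\,dy\,dx\approx\int_\cZ\Im\langle Mv_x,v_x\rangle\,dx\leq C|\cZ|\to0 .$$
Proposition \ref{weyl} shows that $\Tr\rho_+$ is bounded below. So Proposition \ref{alike} gives $\|\psi\|_\cZ\to0$.

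By Lemma \ref{kato}, $\|\psi\|_+\leq C$ and $\|P_0\psi\|_-\to0$. Hence $\psi'=\one_{|P_0|\leq1}\psi$ satisfies $\|\psi-\psi'\|+\|P_0\psi'\|\to0$. Multiply $\psi'$ by a cutoff that rises from $0$ to $1$ inside $\{\lambda^2/4<V<\lambda^2/2\}$. Its gradient is $O(L^2)$, and $W\geq cL^2\lambda^2$ on its support. Lemma \ref{virial}(b) and \eqref{energy} give
$$\|\psi\|_{\{V\geq\lambda^2/2\}}\leq C\|\psi\|_\cZ+o(1)\to0.$$
Thus $\|\psi\|_\cI\to1$. Propositions \ref{weyl} and \ref{alike} with $a=1$ now force $\Tr\rho_+\to c_n|\Omega|$. The same propositions with a general symbol $a$ give the theorem.
\end{proof}

\section{First averaging: the slow field}\label{secslow}
\subsection{Two tools}
Let $t_k=hV(x_k)^{0.9}\varpi_k$ be the coefficient of $\varphi_k$ in $P$, and let $\partial_k=\partial/\partial t_k$.

\begin{lemma}\label{stein}
Let $\mathcal F=\mathcal R+\sum_k\partial_k\mathcal W_k$, where the sum runs over some indices with $\lambda^{1.19}\leq V(x_k)\leq\lambda^2$. Assume that $\mathcal F$ and the $\mathcal W_k$ are smooth in these $t_k$, and that $\mathcal R$, $\mathcal W_k$ and $\partial_k\mathcal F$ are always $O(\lambda^C)$. Assume that, outside an event of probability $Ce^{-L^3}$,
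$$|\mathcal R|^2+\sum_k|\mathcal W_k|\,|\partial_k\mathcal F|\leq e^{-c\sqrt L},\qquad\sum_k|\mathcal W_k|\leq\lambda^{o(1)}.$$
Then $|\mathcal F|\leq e^{-c\sqrt L/3}$ with overwhelming probability.
\end{lemma}
\begin{proof}
Let $p=\lceil L\rceil$. The logarithmic derivative $\mathsf s_k$ of the density of $t_k$ satisfies $\|\mathsf s_k\|_{4p}\leq Cp^2\lambda^{-0.07}$, where norms are taken on the probability space. Insert the expression of $\mathcal F$ into one factor of $\E|\mathcal F|^{2p}$ and integrate by parts. H\"older's inequality gives
$$\|\mathcal F\|_{2p}^2\leq\|\mathcal F\|_{2p}\,\Big\|\mathcal R-\sum_k\mathsf s_k\mathcal W_k\Big\|_{2p}+2p\,\Big\|\sum_k|\mathcal W_k||\partial_k\mathcal F|\Big\|_p .$$
There are $\lambda^{o(1)}$ indices, and the exceptional event contributes at most $\lambda^Ce^{-cL^2}$ to each norm. Thus $\|\mathcal F\|_{2p}\leq CL^{1/2}e^{-c\sqrt L/2}$. Markov's inequality concludes the proof.
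\end{proof}

\begin{lemma}\label{hadamard}
For $y\in\cZ$ there is a function $u_y$ on $B(y,L^{-3})$ with the following properties.
\begin{itemize}
\item On $B(y,h^{0.9})$ it is the outgoing solution of $(-h\Delta-\lambda\kappa(y)^2)u=v_y$.
\item Outside $B(y,2h^{0.9})$ it equals $\mathsf u\,e^{i\mathsf d/h}$, with $|\mathsf u|\asymp|x-y|^{-(n-1)/2}$ and
$$\nabla\mathsf d=\kappa(y)\frac{x-y}{|x-y|}+O(L^C|x-y|+h^{0.2}).$$
\item Its restriction to a ball centered at $y$ depends only on the values of $U$ in that ball.
\item $\|\vartheta(P_0u_y-v_y)\|_-\leq\lambda^{-c}$ for every $|\vartheta|\leq1$ supported in $B(y,L^{-3})$.
\end{itemize}
\end{lemma}
\begin{proof}
After rescaling $B(y,L^{-3})$ to unit size, the metric $(1-h^2U)dx^2$ is $C^\infty$-close to a constant one. Let $\mathsf d$ be the distance to $y$ in this metric. Let $\mathsf u$ solve $2\nabla\mathsf d\cdot\nabla\mathsf u+\mathsf u\,\Delta\mathsf d=0$, normalized at $y$ to match the far field of the free solution. Glue the two functions where $|x-y|\asymp h^{0.9}$. Their relative difference there is $O(h^{0.1})$.

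Estimate the residual on dyadic annuli with Lemma \ref{smoothing}. Freezing the potential in the inner ball costs $L^Ch^{-0.8}h^{0.9}$. The gluing costs $L^Ch^{0.1}$. The term $h\Delta\mathsf u$ costs $L^Ch/\varrho$ at distance $\varrho\geq h^{0.9}$.
\end{proof}

\subsection{Proof of Proposition \ref{noreturn}}
We cut the wave emitted at $y$ into many beams, each of which crosses a different bump. Giving that bump an imaginary height absorbs the beam.

Fix $x$ and $y$. Let $z\in\{0,\eta^4\}$ and $M_z=(P+zA)^{-1}$. We shall show that, with overwhelming probability,
\begin{equation}\label{goal}
\langle M_zv_y,v_x\rangle=g_y(x-y)+O(e^{-c\sqrt L}).
\end{equation}
This implies both assertions, since $M_z=M-zMAM+z^2MAM_zAM$. Uniformity in $x$ and $y$ follows from a net of polynomial size.

Let $\ell=\exp(-(1-|y|)^{-1/2})$, so that $\log(1/\ell)\asymp\sqrt L$. Put
$$D=\ell^{1-1/(2n)},\qquad n_0=(D/\ell)^{n-1},\qquad\tau=L^2/\ell .$$
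Consider the $O(n_0)$ indices $k$ for which $B(x_k,\ell_k)$ meets the sphere of radius $3D$ around $y$. Let $M_{k,t}=(P+zA-it\varphi_k)^{-1}$ for $0\leq t\leq\tau$. By \eqref{crude}, its norm is always at most $L^C/\eta$.

The remaining estimates are made on the event of Lemma \ref{kato} for $E=\R^n$ and $E=B(y,5D)$. On this event,
\begin{equation}\label{Mk}
\|NM_{k,t}N\|\leq L^C/\eta .
\end{equation}
To see this, let $R=(M_{k,t}^{-1}-i)^{-1}$ and $u=Rf$. Then $\|\sqrt{t\varphi_k}\,u\|^2\leq C\|f\|_-\|u\|_+$, and Lemma \ref{smoothing} gives $\|t\varphi_ku\|_-\leq L^C\|\sqrt{t\varphi_k}\,u\|$. Since $\|u\|_+=\|(P_0-i)u\|_-$, it follows that $\|NRN\|\leq L^C$. Now use $M_{k,t}=R-iR^2-RM_{k,t}R$. Lemmas \ref{smoothing} and \ref{kato} also give
\begin{equation}\label{short}
\|(P+zA-P_0)u\|_-\leq L^CD^{1/2}\|u\|_+\qquad\text{if }\supp u\subset B(y,5D).
\end{equation}

Let $\vartheta_0$ be a cutoff equal to $1$ on $B(y,D)$ and supported in $B(y,2D)$. Put $f=-[P_0,\vartheta_0]u_y$. Then $\|f\|_-+\|\vartheta_0u_y\|_+\leq L^C$. Lemma \ref{hadamard}, \eqref{Mk} and \eqref{short} give
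$$\langle M_zv_y,v_x\rangle=g_y(x-y)+\mathcal F+O(e^{-c\sqrt L}),\qquad\mathcal F=\langle M_zf,v_x\rangle .$$

Take a partition of unity $(\vartheta_k)$ at scale $\ell$ on the sphere of radius $3D$, subordinate to the balls $B(x_k,\frac32\ell_k)$. Extend it to be constant on half-lines from $y$, and let $f_k=\vartheta_kf$. These functions do not depend on the selected $t_k$, and $\|f_k\|_-\leq L^Cn_0^{-1/2}$. The resolvent is holomorphic in $t_k$. Hence $\mathcal F=\mathcal R+\sum\partial_k\mathcal W_k$, with
$$\mathcal R=\sum_k\langle M_{k,\tau}f_k,v_x\rangle,\qquad\mathcal W_k=i\int_0^\tau\langle M_{k,t}f_k,v_x\rangle\,dt .$$
By \eqref{Mk}, $|\mathcal W_k|\leq L^C\eta^{-1}\ell^{-1}n_0^{-1/2}$. By Lemma \ref{smoothing},
$$\sum_k|\partial_k\mathcal F|\leq C\|M_zf\|_{B(y,4D)}\|M_z^*v_x\|_{B(y,4D)}\leq L^C\eta^{-2}D .$$
Therefore $\sum|\mathcal W_k||\partial_k\mathcal F|\leq L^C\eta^{-3}(D/\ell)^{(3-n)/2}\leq e^{-c\sqrt L}$, because $n\geq4$.

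It remains to bound $\mathcal R$. Let $\tilde\vartheta$ be a cutoff equal to $1$ on $B(y,4D)$ and supported in $B(y,5D)$. Define the damped beam
$$u_k(x')=\big(\vartheta_k(1-\vartheta_0)\tilde\vartheta u_y\big)(x')\,\exp\Big(-\frac\tau{2\kappa(y)}\int_{[y,x']}\varphi_k\Big).$$
On $\supp\vartheta_k\cap\supp\nabla\tilde\vartheta$, the exponential is at most $e^{-cL^2}$. Since $\nabla\mathsf d$ is radial up to $O(L^CD)$, we get
$$(P_0-i\tau\varphi_k)u_k=f_k+r_k,\qquad\|r_k\|\leq L^C\frac D\ell\Big(\frac D{n_0}\Big)^{1/2}.$$
This equation and Lemma \ref{smoothing} give $\|u_k\|_+\leq L^Cn_0^{-1/2}$. Also $\langle u_k,v_x\rangle=O(h^\infty)$. Using \eqref{Mk} and \eqref{short} and summing over $k$, we obtain
$$|\mathcal R|\leq L^C\eta^{-1}\frac D\ell\,(n_0D)^{1/2}=L^C\eta^{-1}\ell^{\frac14-\frac1{2n}} .$$
Lemma \ref{stein} now proves \eqref{goal}.\qed

\subsection{Proof of Proposition \ref{weyl}}\label{secweyl}
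Let $\alpha=L^{10}\sum\varphi_k$, where the sum is over the indices with $\lambda^{1.24}\leq V(x_k)\leq\lambda^{1.28}$. Put $M_t=(P-it\alpha)^{-1}$ for $0\leq t\leq1$.

Let $f$ be supported in $\cI$. By \eqref{morawetz} with $\varrho=h$ and interior elliptic estimates, $u=M_tf$ satisfies $|u|+|h\nabla u|\leq L^Ch^{(1-n)/2}\|u\|$ on $\{\lambda^{1.205}\leq V\leq\lambda^{1.285}\}$. For a subset $E$ of that region, it follows that
\begin{equation}\label{HS}
h^{n-1}\big(\|\one_EM_t\one_\cI\|_\HS^2+\|\one_E\,h\nabla M_t\one_\cI\|_\HS^2\big)\leq L^C|E|\,\|M_t\|^2 .
\end{equation}
The same holds for $M_t^*$.

\paragraph{Step 1: reduction to $\Im M$.}
Let $\theta'$ rise from $0$ to $1$ in $\{\lambda^{1.21}\leq V\leq\lambda^{1.22}\}$. Then $\theta'M\one_\cI=M[P,\theta']M\one_\cI$. By \eqref{Mbound} and \eqref{HS}, the operator $h^{(n-1)/2}N\theta'M\one_\cI$ has tempered Hilbert--Schmidt norm. The same is true with $M^*$ in place of $M$. Hence \eqref{elliptic} and \eqref{ward} give
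$$\Tr(A\rho_\pm)\approx h^{n-1}\Tr(A\Im M).$$

\paragraph{Step 2: the slow field acts as an absorber.}
Let $\mathcal F=h^{n-1}\Tr A(M_0-M_1)$, and let $M_t^{(k)}$ be $M_t$ with $t_k$ set to $0$. Holomorphy gives $\mathcal F=\sum\partial_k\mathcal W_k$, with
$$\mathcal W_k=iL^{10}h^{n-1}\int_0^1\Tr A\big(M_t-M_t^{(k)}\big)\,dt .$$
Let $\vartheta$ be a cutoff equal to $1$ on $\supp\varphi_k$ and supported in $B(x_k,4\ell_k)$. Then
$$\one_\cI\big(M_t-M_t^{(k)}\big)\one_\cI=-\one_\cI M_t^{(k)}[P,\vartheta]M_t\one_\cI.$$
So \eqref{crude} and \eqref{HS} give $|\mathcal W_k|\leq\eta^{-3}\ell_k^{n-1}$ and $|\partial_k\mathcal F|\leq\eta^{-3}\ell_k^n$. Since $\sum\ell_k^n\leq C$, Lemma \ref{stein} shows that $\mathcal F\to0$ almost surely.

We are left with
$$h^{n-1}\Tr(A\Im M_1)=\Tr(A\mathcal E\mathcal E^*),\qquad\mathcal E=h^{(n-1)/2}\one_\cI M_1\sqrt{\mathsf a},\qquad\mathsf a=\alpha+\eta\theta+\gamma\chi^2 .$$
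The rest of the proof is deterministic.

\paragraph{Step 3: reduction to finitely many needles.}
Fix $j$. Define $M^j$ and $\mathcal E^j$ like $M_1$ and $\mathcal E$, keeping only the needles $F_{\leq j}$. Lemma \ref{virial} and \eqref{crude} remain valid.

For either system, suppose that $(P-i\alpha)u=f+\sqrt{\mathsf a}\,g$ with $f$ supported in $\cI$. Then
$$\|\sqrt{\mathsf a}\,u\|^2\leq\|f\|\|u\|_\cI+\|g\|\|\sqrt{\mathsf a}\,u\|.$$
Cut $u$ off in $\{\lambda^{1.25}\leq V\leq\lambda^{1.27}\}$, where $\mathsf a\geq L^{10}$. The resulting function $\tilde u$ solves $P_0\tilde u=f+\sqrt{\mathsf a}\,\tilde g$, with $\|\tilde g\|\leq C(\|g\|+\|\sqrt{\mathsf a}\,u\|)$. Lemma \ref{virial}(a) gives
\begin{equation}\label{open}
\|\tilde u\|^2+\int|P_0\tilde u|\,(|\tilde u|+|h\nabla\tilde u|)\leq C(\|f\|+\|g\|)^2 .
\end{equation}
The constant does not depend on $j$, and the same bound holds for the adjoint equation.

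Take $f=0$, cut $\tilde u$ off at distance $\delta\in[h,1]$ from $F_{\leq j}$, and use \eqref{morawetz} with $\varrho=h$. Taking the supremum over $g$, we find that the kernel of $\mathcal E^j$ satisfies
\begin{equation}\label{pointwise}
\|\mathcal E^j(x,\cdot)\|^2\leq C/\delta\qquad\text{if }\dist(x,F_{\leq j})\geq\delta .
\end{equation}

Now let $u=M_1\sqrt{\mathsf a}\,g$, $u^j=M^j\sqrt{\mathsf a}\,g$ and $w=M_1^*f$, with $f\in L^2(\cI\setminus F)$. Green's formula gives
$$|\langle u^j-u,f\rangle|\leq\sum_{j<i\leq J}\|u^j\|_{\partial F_i}\,\|h\partial_\nu w\|_{\partial F_i}.$$
By \eqref{force} and \eqref{open}, $|\partial F_i|\,\|h\partial_\nu w\|^2_{\partial F_i}\leq C\epsilon_i\|f\|^2$. Take the supremum over $f$ and sum over an orthonormal basis of vectors $g$. On $F_i$ and its boundary we use \eqref{pointwise} with $\delta=\delta_i$. Since $|F_i|\leq\epsilon_i$, we get
$$\|\mathcal E-\mathcal E^j\|_\HS\leq C\sum_{i>j}(\epsilon_i/\delta_i)^{1/2}\leq C3^{-j}.$$
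It therefore suffices to prove, for each fixed $j$ and with $\Omega_j=\B\setminus F_{\leq j}$, that
\begin{equation}\label{fixedj}
\Tr(A\mathcal E^j\mathcal E^{j*})\to c_n|\Omega_j|\int a\,d\mu_{\Omega_j}.
\end{equation}

\paragraph{Step 4: geometric optics.}
Let $\mathsf B$ be a pseudodifferential operator whose kernel is compactly supported in $\Omega_j\times\Omega_j$, with compactly supported symbol $\mathsf b$. Let $\vartheta\in C_c^\infty(\Omega_j)$. By \eqref{open} and the equation, $\|(h\Delta+\lambda+i)\vartheta u^j\|\leq C\|g\|$. Hence
\begin{equation}\label{ac}
\|\mathsf B\mathcal E^j\|_\HS^2\leq Ch^{n-1}\|\mathsf B(h\Delta+\lambda+i)^{-1}\|_\HS^2\leq C\int|\mathsf b|^2d\mu_{\Omega_j}+o(1),
\end{equation}
where $C$ depends only on a compact set containing the spatial support. By ellipticity, frequencies away from $|\xi|=1$ contribute $O(h^\infty)$ on compact sets. So every limit of $\mathcal E^j\mathcal E^{j*}$ is, over $\Omega_j$, absolutely continuous with respect to $\mu_{\Omega_j}$.

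Call a point of $\Omega_j\times S^{n-1}$ \emph{regular} if its forward billiard ray reaches $\partial\B$ after finitely many transversal reflections at smooth boundary points. Almost every point is regular. Indeed, almost every ray has only such reflections, and finitely many in finite time \cite{CFS}. A ray of this kind that stays among the needles for a time $t$ carries a quasimode with error $O(1/t)$ \cite{Ralston}. For large $t$, this contradicts \eqref{open}.

Let $\mathsf B$ be microlocalized near a regular point. The WKB construction with transversal reflections gives $M^j\mathsf B$ and $M^j\mathsf B^*$ modulo $O(h^\infty)$. Here we use that $h^2U\to0$ in $C^\infty$ on $\{V\leq\lambda^{1.29}\}$. We also use that $\alpha\geq L^{10}$ on a layer of thickness $c/L$, so that the wave is $O(h^\infty)$ before it leaves this region. There are two consequences.

First, the rays never come back to the microsupport of $\mathsf B$. Only short times then contribute to $\mathsf BM^j\mathsf B^*$, and
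$$\|\mathsf B\mathcal E^j\|^2_\HS=h^{n-1}\Tr(\mathsf B\,\Im M^j\,\mathsf B^*)\to\frac\pi{(2\pi)^n}\int|\mathsf b|^2\,\delta(|\xi|^2-1)\,dx\,d\xi .$$
With \eqref{ac}, this identifies the limit over $\Omega_j$ as $c_n|\Omega_j|\mu_{\Omega_j}$.

Second, let $E_\delta$ be the $\delta$-neighborhood of $F_{\leq j}$. Transversality gives
\begin{equation}\label{transv}
\lim_{\delta\to0}\limsup_{h\to0}\|\one_{E_\delta}M^j\mathsf B\|=0.
\end{equation}
Take $\vartheta\in C_c^\infty(\B)$ equal to $1$ near $F_{\leq j}$. Then $\vartheta\mathcal E^j=M^j[P,\vartheta]\mathcal E^j$. By \eqref{ac}, the operator $[P,\vartheta]\mathcal E^j$ is a finite sum of terms microlocalized near regular points, plus a remainder of arbitrarily small Hilbert--Schmidt norm. Apply \eqref{transv} to those terms and \eqref{open} to the remainder. It follows that no mass concentrates on $\partial F_{\leq j}$. By \eqref{pointwise}, none concentrates on $\partial\B$. This proves \eqref{fixedj}.\qed

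\section{Second averaging: the fast field}\label{secfast}
In this section we fix all the randomness except $G$. We assume Lemma \ref{kato} for $X'$, the bounds \eqref{sup} for its terms, and the conclusions of Proposition \ref{noreturn} for $A$ and for the identity.

\subsection{A Markov chain with a spectral gap}
On $\supp\chi$, define
$$\mathsf Qf(y)=\frac\Gamma{\gamma(y)}\int\gamma\chi^2(x)\,|k(x,y)|^2f(x)\,dx,\qquad d\pi=\gamma^2\chi^2dx .$$
This kernel describes where a wave scattered at $y$ is scattered next. It is symmetric in $L^2(\pi)$. By \eqref{elliptic}, \eqref{ward} and Proposition \ref{noreturn}, $\mathsf Q1\approx1$ uniformly.

\begin{lemma}\label{gap}
Let $\nu$ be a positive measure on $\supp\chi$ with tempered mass. Suppose that $\nu(\mathsf Qf)\approx\nu(f)$ uniformly for $|f|\leq1$. Then $\nu\approx c_\nu\pi$ in total variation, where $c_\nu=\nu(1)/\pi(1)$.
\end{lemma}
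\begin{proof}
We first prove a Poincar\'e inequality. Let $f$ be real, with Lebesgue mean zero on $\cC'$, and put
$$\mathcal D(f)=\iint\chi^2(x)\chi^2(y)\,|k(x,y)|^2\,|f(x)-f(y)|^2\,dx\,dy .$$
We claim that
\begin{equation}\label{poincare}
\|\chi f\|^2\leq L^C\mathcal D(f).
\end{equation}

The idea is to compare $M$ with a local resolvent. Let $\mu=L^5$ and $R=(P-i\mu)^{-1}$. Then $\|R\|\leq1/\mu$ and $\|NRN\|\leq C$. Conjugating by $e^{c\mu\dist(\cdot,\cC')}$ and taking imaginary parts shows that $R\one_{\cC'}$ is $O(h^\infty)$ at distance $cL^{-2}$ from $\cC'$. The same holds for $R^*$, and for slightly enlarged sets.

Multiply the function $u_y$ of Lemma \ref{hadamard} by $e^{-\mu\mathsf t}$, and cut it off at radius $L^{-3}$. Here $\mathsf t\asymp|x-y|$ is the travel time, given by $2\nabla\mathsf d\cdot\nabla\mathsf t=1$ and smoothed near $y$. The result solves $(P_0-i\mu)u=v_y$ up to $O(\lambda^{-c})$ in $\|\cdot\|_-$. By Lemma \ref{kato}, it is within $L^C\Gamma^{1/3}$ of $Rv_y$ in $L^2$.

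Let $k_R(x,y)=(\beta Rv_y)(x)$, which is symmetric. We have just seen that $|k_R|\geq c$ on $\{1\leq\mu|x-y|\leq2\}$, up to an error whose rows and columns have $L^2$ norm at most $L^C\Gamma^{1/3}$. Now cover the connected shell $\cC'$ by $L^C$ cells of size $1/(10\mu)$, and join any two cells by a chain of jumps of this length. We obtain
\begin{equation}\label{localP}
\|f\|_{\cC'}^2\leq L^C\iint_{\cC'\times\cC'}|k_R(x,y)|^2|f(x)-f(y)|^2\,dx\,dy .
\end{equation}

Put $M'=\beta M\beta$, $R'=\beta R\beta$, $\mathsf J=1+i\mu R'$ and $f_0=f\one_\cC$. Then $\|\mathsf J\|\leq C$. The identity $R=M+i\mu RM$ gives $\mathsf JM'=R'+\mathsf E$, where $\mathsf E=i\mu\beta R(\beta^2-1)M\beta$. Together with its transpose, this yields
$$\mathsf J[M',f_0]\mathsf J=[R',f_0]+\mathsf Ef_0\mathsf J-\mathsf Jf_0\mathsf E^{\top}.$$
By the locality of $R$ and \eqref{elliptic}, the operators $\one_{\cC'}\mathsf J(1-\one_\cC)$ and $\one_{\cC'}\beta R(\beta^2-1)$ are $O(\lambda^{-c})$. The norms $\|Mv_y\|$ are tempered. Compress the last identity to $\cC'$, multiply it by $h^{(n-1)/2}$ and take Hilbert--Schmidt norms. With \eqref{localP}, we get
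\begin{equation}\label{coreP}
\|f\|_{\cC'}^2\leq L^C\mathcal D(f)+\lambda^{-c}\|f\|_\cC^2.
\end{equation}

Since $\mathsf Q1\approx1$, we have $\|Mv_y\|^2\geq c/\Gamma$. The first bound in \eqref{Mbound} then gives $\mathsf Q\one_{\cC'}(y)\geq L^{-C}$ for all $y\in\supp\chi$. Integrate the inequality $|f(y)|^2\leq2|f(x)-f(y)|^2+2|f(x)|^2$ against $\one_{\cC'}(x)\mathsf Q(y,dx)\pi(dy)$. This gives $\|\chi f\|^2\leq L^C(\mathcal D(f)+\|f\|_{\cC'}^2)$. Together with \eqref{coreP}, it proves \eqref{poincare}.

The operator $\mathsf Q'=\frac12\mathsf Q+(1-\frac12\mathsf Q1)$ is exactly Markov and reversible for $\pi$. Its spectrum lies above $-1/2$. By \eqref{poincare}, its spectral gap is at least $\Gamma L^{-C}$. Moreover,
$$\|\mathsf Q'f\|_\infty\leq\tfrac23\|f\|_\infty+\lambda^C\|f\|_{L^2(\pi)}.$$
After $\lceil\Gamma^{-2}\rceil$ iterations, every function with $|f|\leq1$ is therefore uniformly within a negligible distance of its $\pi$-mean. The integral against $\nu$ changes by a negligible amount at each of these iterations.
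\end{proof}

\subsection{Polynomials of moderate degree}
Identify $L^2$ of the white noise defining $G$ with its bosonic Fock space. Multiplication by $G(x)$ is then $\mathsf c_x+\mathsf c_x^*$, where $\mathsf c_x^*$ creates $K_{i_0}(x-\cdot)$. We have $[\mathsf c_y,\mathsf c_x^*]=\mathsf C(y-x)$, where $\mathsf C$ is the covariance of $G$. Let $\mathfrak F_q$ be the space of polynomials of degree at most $q$. Since $0\leq\widehat K\leq1$,
\begin{equation}\label{number}
\int\|\mathsf c_x\Xi\|^2dx\leq q\|\Xi\|^2\qquad(\Xi\in\mathfrak F_q).
\end{equation}
From now on, functions take their values in $\mathfrak F_q$ for some $q=\lambda^{o(1)}$, and operator bounds refer to such functions. Define $(bu)(x)=\sigma\mathsf c_xu(x)$. Then
$$\mathcal P=P_1+\chi(b+b^*).$$

A first, crude bound is
\begin{equation}\label{bcrude}
\|bu\|_\cZ\leq\lambda^{o(1)}\|u\|_+ .
\end{equation}
For the part $\beta u$, it follows from $\|(b\beta u)(x)\|\leq\Gamma^{1/2}\|v_x\|_-\|\mathsf c_xu\|_+$ and \eqref{number}. For the part $(1-\beta)u$, it follows from \eqref{elliptic} and $\|b\|\leq C(q\lambda)^{1/2}$.

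Let $\beta_0(hD)$ be a Fourier cutoff that equals $1$ for $|\xi|\leq3/2$ and is supported in $|\xi|\leq2$. Put
$$\Pi=\beta_0\Op_h(\mathsf p)\beta_0,\qquad\mathsf p(x,\xi)=\tilde\chi(x)\,\vartheta\big(h^{-0.1}(|\xi|^2-\kappa(x)^2)\big).$$
Here $\vartheta\in C_c^\infty(\R;[0,1])$ equals $1$ near $0$, and $\tilde\chi$ is a slightly wider version of $\chi$, equal to $1$ near $\supp\chi$. The symbol calculus gives the following facts.
\begin{itemize}
\item $\|\Pi\|\leq1+\lambda^{-c}$, and $\Pi$ commutes with $s$, $\bar s$ and $\gamma^{\pm1}$ up to $O(\lambda^{-c})$.
\item The range of $\Pi$ is concentrated in $\supp\tilde\chi\subset\cZ$, up to $O(h^\infty)$.
\item By ellipticity and the bound $|h^2Y|\leq Ch^{0.2}$,
\begin{equation}\label{shell}
\|(1-\Pi)\chi u\|\leq\lambda^{-c}\|u\|_+ .
\end{equation}
\end{itemize}

\begin{lemma}\label{free}
We have $\|N^{-1}b^*\Pi\|\leq L^C\Gamma^{1/2}$ and $\Pi bMb^*\Pi\approx\Pi s\Pi$. Moreover, let $\mathsf B=M_1'A'M_2'$, with $M_1',M_2'\in\{M,M^*\}$ and $A'$ any operator on $L^2(\R^n)$ of norm at most $1$. Then, uniformly in $A'$,
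\begin{equation}\label{diag}
\Pi b\,\mathsf B\,b^*\Pi\approx\Pi\,\Gamma\langle\mathsf Bv_y,v_y\rangle\,\Pi ,
\end{equation}
where the middle factor on the right is multiplication by a function of $y$.
\end{lemma}
\begin{proof}
First let $\mathsf B$ be any operator with $\|N\mathsf BN\|\leq1$. The range of $b^*\Pi$ has frequencies $|\xi|\leq12$. So we may replace $\sigma^2\mathsf B$ by $\sigma^2\beta\mathsf B\beta$, whose kernel is $B(y,x)=\Gamma\langle\mathsf Bv_x,v_y\rangle$. Only points $x,y\in\cZ$ matter. There, Lemma \ref{smoothing} gives
$$|B(y,x)|\leq L^C\Gamma,\qquad\int_{|x'-x|\leq\varrho}|B(y,x')|^2dx'\leq L^Ch^{n-1}\varrho\quad(\varrho\geq h).$$
The commutation relation splits $b\beta\mathsf B\beta b^*u$ into two terms:
\begin{equation}\label{wick}
\int\mathsf C(y-x)B(y,x)u(x)\,dx+\int B(y,x)\,\mathsf c_x^*\mathsf c_yu(x)\,dx .
\end{equation}

We show that the second term is small when $u=\Pi u'$. By \eqref{number} and its adjoint, its norm is at most $q\sup_y\|B(y,\cdot)\Pi\|\,\|u'\|$, where $B(y,\cdot)$ acts by multiplication. Up to $O(\lambda^{-c})$, we may replace $\Pi$ by the left quantization $\Pi'$ of $\mathsf p$. Since $\mathsf p$ is radial in $\xi$, the kernel of $\Pi'\Pi'^*$ is bounded by $Ch^{0.1-n}(1+|x-x'|/h)^{-(n-1)/2}$. Schur's test with the weight $|B(y,\cdot)|$, and a sum over dyadic annuli, give
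$$\|B(y,\cdot)\Pi'\|^2\leq\sup_x\int|\Pi'\Pi'^*(x,x')|\,|B(y,x')|^2dx'\leq L^Ch^{0.1}.$$
So the second term in \eqref{wick} is $O(\lambda^{-c})$.

The function $\mathsf C$ is bounded in $L^1$ and concentrated at scale $h$. So the first term has norm at most $C\sup|B|$. Taking $\mathsf B=N^{-2}$ proves the first assertion.

For $\mathsf B=M$, Proposition \ref{noreturn} lets us replace the kernel of the first term by $\Gamma\mathsf C(y-x)g_x(y-x)$. This is the kernel of a pseudodifferential operator whose symbol is smooth, radial in $\xi$, and equal to $s(x)$ when $|\xi|=\kappa(x)$. The second assertion follows.

For \eqref{diag}, put $v_y^0=h^{(n-1)/2}\beta_0\delta_y$. Dividing in Fourier space, we write $v_y-v_y^0=(-h\Delta-\lambda\kappa(y)^2)w$, where $w$ is concentrated at scale $h$ and $\|w\|\leq Ch^{1/2}$. Near $y$, this operator differs from $P$ by a potential of size $O(h^{-0.8})$. Lemma \ref{smoothing} and \eqref{Mbound} therefore give $\|M(v_y-v_y^0)\|\leq\lambda^{-c}$, and likewise for $M^*$. So we may replace $v$ by $v^0$ in the kernel $B$. The function $x\mapsto B(y,x)u(x)$ then has frequencies $|\xi|\leq4$, on which convolution with $\mathsf C$ is the identity. The first term in \eqref{wick} becomes $B(y,y)u(y)$.
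\end{proof}

\begin{lemma}\label{fock}
Let $\Psi$ be $\mathfrak F_q$-valued, with $\|\Psi\|_+\leq1$ and $\|\mathcal P\Psi\|_-\leq2\eta$. Then
$$\langle A\Psi,\Psi\rangle\approx\bar A\,\|\Psi\|^2,\qquad\bar A=\Tr(A\rho_+)/\Tr\rho_+ .$$
\end{lemma}
\begin{proof}
Define
$$\Phi_+=\gamma^{-1}\Pi(b+\bar s\chi)\Psi,\qquad\Phi_-=\gamma^{-1}\Pi(b+s\chi)\Psi,$$
$$\Psi_+=Mb^*\Pi\Phi_+,\qquad\Psi_-=M^*b^*\Pi\Phi_- .$$
By Lemma \ref{free} and \eqref{Mbound}, the norms $\|\Phi_\pm\|$ and $\|\Psi_\pm\|_+$ are tempered. By \eqref{shell},
\begin{equation}\label{algebra}
\Phi_--\Phi_+=2i\chi\Psi+O(\lambda^{-c}),\qquad s\Phi_+-\bar s\Phi_-=2i\Pi b\Psi+O(\lambda^{-c}).
\end{equation}

\emph{Step 1: $\chi\Psi_\pm\approx-\Phi_\pm$.} The equation for $\Psi$ gives
$$\Psi\approx-M^*\chi(b+\bar s\chi)\Psi-M^*b^*\chi\Psi$$
in $\|\cdot\|_+$. By \eqref{bcrude} and \eqref{shell}, we may insert $\Pi$ after the first factor $\chi$ and after $b^*$. Apply $\Pi b$, and use $\Pi bM^*b^*\Pi\approx\Pi\bar s\Pi$. We obtain
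$$\gamma\Phi_+\approx-\mathsf R^*\gamma\Phi_+,\qquad\mathsf R=\chi Mb^*\Pi .$$
On the other hand, \eqref{ward} and Lemma \ref{free} give
$$\mathsf R^*\gamma\mathsf R\leq\Pi b\,(\Im M)\,b^*\Pi\approx\Pi\gamma\Pi ,$$
which is at most $\gamma$ up to a negligible error. Expanding the square now shows that $\|\gamma^{1/2}(\mathsf R\Phi_++\Phi_+)\|^2\approx0$. This is the claim for the sign $+$. For the other sign, exchange $M$ with $M^*$ and $s$ with $\bar s$. By \eqref{shell}, we also get $\Pi\Phi_\pm\approx\Phi_\pm$.

\emph{Step 2: $2i\Psi\approx\Psi_+-\Psi_-$.} Let $\Upsilon=2i\Psi-\Psi_++\Psi_-$. Step 1 and \eqref{algebra} give $\chi\Upsilon\approx0$. In the norm $\|\cdot\|_-$,
$$P_1\Upsilon\approx-2i\chi(b+b^*)\Psi+b^*\Pi(\Phi_--\Phi_+)+\chi(s\Phi_+-\bar s\Phi_-).$$
The right side is negligible by \eqref{algebra}, \eqref{bcrude} and \eqref{shell}. Hence $\|P\Upsilon\|_-\approx0$, and \eqref{Mbound} gives $\Upsilon\approx0$.

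\emph{Step 3: conclusion.} Let $d\nu_\pm=\gamma(y)\|(\Pi\Phi_\pm)(y)\|^2dy$. By Step 1, these measures have negligible mass outside $\supp\chi$. For $|f|\leq1$, Step 1, \eqref{diag} and \eqref{elliptic} give
$$\nu_\pm(f)\approx\langle\gamma\chi^2f\,\Psi_\pm,\Psi_\pm\rangle\approx\nu_\pm(\mathsf Qf).$$
By Lemma \ref{gap}, $\nu_\pm\approx c_\pm\pi$ with tempered $c_\pm$. Using \eqref{diag} again, we find
$$\langle A\Psi_\pm,\Psi_\pm\rangle\approx c_\pm\Gamma\Tr(A\rho_\pm).$$
The cross term is $\langle A\Psi_+,\Psi_-\rangle=\langle\Pi bMAMb^*\Pi\Phi_+,\Phi_-\rangle$. It is negligible by \eqref{diag} and Proposition \ref{noreturn}. Therefore
$$4\langle A\Psi,\Psi\rangle\approx(c_++c_-)\Gamma\Tr(A\rho_+).$$
The same formula holds for the identity, with the same $c_\pm$. Comparing the two proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{alike}}
Let $t=\lceil\eta^{-2}\rceil$, $p=\lceil L\rceil$ and $q=10pt=\lambda^{o(1)}$. Put
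$$\mathcal H=N^{-1}\mathcal PN^{-1},\qquad\mathcal Q=(1-\mathcal H^2/4)^t .$$
By Lemmas \ref{kato} and \ref{free} and by \eqref{shell}, the compression of $\mathcal H$ to degree at most $q$ has norm at most $2$. Each application of $\mathcal H$ raises the degree by at most one. So, for a unit vector $\Xi$ of degree at most $4pt$, we can compute $\mathcal Q\Xi$ and $\mathcal H\mathcal Q\Xi$ with this compression. The spectral theorem gives $\|\mathcal Q\Xi\|\leq1$ and $\|\mathcal H\mathcal Q\Xi\|\leq2\eta$. Thus Lemma \ref{fock} applies to $\Psi=N^{-1}\mathcal Q\Xi$.

Let $\Pi_0=\one_{|P_0|\leq\lambda^3}$, which has rank at most $\lambda^C$. Consider the selfadjoint random matrix
$$\mathcal Y=\Pi_0\mathcal QN^{-1}(A-\bar A)N^{-1}\mathcal Q\Pi_0 .$$
It is a polynomial of degree at most $4t$ in $G$. We have just shown that its compression to degree at most $4pt$ has norm bounded by a negligible number $\delta$. Apply $\mathcal Y^p$ to an orthonormal basis of the range of $\Pi_0$, whose elements have degree zero. This gives
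$$\E\Tr\mathcal Y^{2p}\leq\lambda^C\delta^{2p}.$$
So $\|\mathcal Y\|\leq L\delta$ with overwhelming probability.

Fix a realization of $G$ for which this bound, Lemma \ref{kato} and \eqref{sup} hold. Then $\|\mathcal H\|\leq2$. Let $\|\psi\|=1$ and $\|\mathcal P\psi\|\leq\lambda^{-c}$. We have $\|N\psi\|\leq C$ and $\|\mathcal HN\psi\|\leq\lambda^{-c}$, so $\mathcal QN\psi=N\psi+O(t\lambda^{-c})$. Also $\|P_0\psi\|\leq\lambda^{1/2}$, so $\Pi_0N\psi\approx N\psi$. Hence
$$\langle(A-\bar A)\psi,\psi\rangle\approx\langle\mathcal YN\psi,N\psi\rangle\approx0 .$$
This proves Proposition \ref{alike} and completes the proof of Theorem \ref{main}.\qed

\section{Further comments}\label{seccomments}
\subsection{Proof of Corollary \ref{cor}}
Let $f=\one_\omega-|\omega|/|\Omega|$. Since $\mu_\Omega$ has mass one, Theorem \ref{main} implies that $|\psi|^2dx$ converges weakly to the uniform measure on $\Omega$. Hence $\langle f\psi,\psi\rangle\to0$, uniformly over the unit vectors of that theorem. This contains the first assertion.

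Let $\mathsf E_m$ be the spectral projector of $-\Delta$ on $[m,m+1)$. By polarization, $\|\mathsf E_{m+l}f\mathsf E_m\|\to0$ as $m\to\infty$, for each fixed $l$. If $\hat g$ has compact support, the operator $\int g(t)e^{it\Delta}fe^{-it\Delta}dt$ has finitely many nonzero block diagonals. Its blocks tend to zero, so it is compact. Approximating $\one_{[0,T]}$ by such functions $g$ in $L^1$ proves the second assertion.

The Gramian is thus a nonnegative Fredholm operator, and it remains to show that its kernel $\mathcal N_T$ is trivial. These kernels are finite dimensional and decrease with $T$. So they are constant on some subinterval of $(0,T)$. Their common value there is invariant under $e^{-it\Delta}$ for small $t>0$. If it were nonzero, it would contain an eigenfunction vanishing on $\omega$. This is impossible, because eigenfunctions are analytic and $\Omega$ is connected.\qed

\subsection{Limits of the result and open problems}
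\begin{remark}
We do not treat dimensions $2$ and $3$. The assumption $n\geq4$ enters Lemma \ref{needles}, which needs axes of codimension at least three. It also enters the count of beams in the proof of Proposition \ref{noreturn}.
\end{remark}

\begin{remark}
The domain has infinitely many holes, and it is not Lipschitz near the unit sphere. Whether some Lipschitz or piecewise smooth domain is QUE remains open.
\end{remark}

\begin{remark}
Theorem \ref{main} supplies the QUE hypothesis of \cite{PTZ}. It does not supply the uniform $L^p$ bounds that are assumed there alongside it, and Corollary \ref{cor} does not need them. We do not know whether $\int_\omega|\phi_j|^2\to|\omega|/|\Omega|$ for every measurable set $\omega$.
\end{remark}

\end{document}
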